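\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=31mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lop}{\mathcal L}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title[Serrin's problem in epigraphs]
{A Bernstein Theorem for Serrin's Overdetermined Problem in Epigraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a $C^2$ epigraph in $\R^{n+1}$, $1\le n\le7$, is a halfspace if it carries a bounded positive solution of $\Delta u+f(u)=0$ with zero Dirichlet data and nonzero constant Neumann data, where $f$ is locally Lipschitz and $f(\sup u)\le0$. The solution is not assumed to be monotone, and nothing is assumed about the graph at infinity. For nonlinearities of Allen--Cahn type, this settles the epigraph problem of Berestycki, Caffarelli and Nirenberg in the optimal range of dimensions. The proof combines the compactness--rigidity scheme of Chen and Lan with a sharp volume inequality obtained by sliding balls.
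\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns Serrin's overdetermined problem in the region above an entire graph. Given $\varphi\in C^2(\R^n)$, let
\[
 \Omega:=\{(x,x_{n+1})\in\R^{n+1}:x_{n+1}>\varphi(x)\},
\]
and consider bounded solutions $u\in C^2(\overline\Omega)$ of
\begin{equation}\label{eq:serrin}
 \begin{cases}
 \Delta u+f(u)=0,\quad u>0&\text{in }\Omega,\\
 u=0,\quad |Du|=c&\text{on }\partial\Omega.
 \end{cases}
\end{equation}
Here $f\colon[0,\infty)\to\R$ is locally Lipschitz and $c>0$ is a constant. When $f(0)\ge0$, the positivity of $c$ is forced by Hopf's lemma. In the plane, $u$ is the stream function of a steady ideal flow bounded by a free streamline. In every dimension, \eqref{eq:serrin} describes critical points of a one-phase free boundary energy.Serrin \cite{Serrin} proved that a bounded domain on which \eqref{eq:serrin} is solvable is a ball. Berestycki, Caffarelli and Nirenberg \cite{BCN97} took up the case of epigraphs, for $f$ of \emph{Allen--Cahn type}. This means that, for some $\mu,\delta_0>0$,
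\begin{equation}\label{eq:AC}
 f>0\ \text{on }(0,\mu),\qquad f\le0\ \text{on }[\mu,\infty),\qquad
 f(t)\ge\delta_0t\ \text{for small }t>0,
\end{equation}
and that $f$ is nonincreasing in a left neighborhood of $\mu$. They showed that $\Omega$ is a halfspace if $\varphi$ is Lipschitz and asymptotically flat, and raised the question of what happens for a general epigraph. Farina--Valdinoci \cite{FV} treated Lipschitz graphs with $n\le2$. For $n\ge8$, del Pino--Pacard--Wei \cite{DPW} constructed nonflat examples from the Bombieri--De Giorgi--Giusti minimal graph. The question is thus the counterpart, for \eqref{eq:serrin}, of the Bernstein problem and of De Giorgi's conjecture.

The closest earlier work is that of Wang--Wei \cite{WW}. For a class of Allen--Cahn type nonlinearities, they obtained a halfspace when $n=1$, when $\varphi$ is globally Lipschitz, and when $n\le7$ and $\partial_{x_{n+1}}u>0$ in $\Omega$. Ros--Ruiz--Sicbaldi \cite{RRS} solved the planar case for general $f$. More recently, Beuvin--Farina \cite{BF} proved rigidity when $\varphi$ is bounded from below, for Allen--Cahn type $f$ in all dimensions and for general $f$ when $n\le2$. To our knowledge, the problem for an arbitrary epigraph has remained open in each of the dimensions $2\le n\le7$.

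The difficulty is that the graph property of $\partial\Omega$ does not evidently pass to the other level sets of $u$. Moving planes have no starting position when $\varphi$ is unbounded below, and the sliding method degenerates along nearly vertical parts of the boundary. Without monotonicity, $u$ is not known to be minimizing or even stable, and no sharp energy bound is at hand. We show that the graph property alone suffices.

\begin{theorem}[Bernstein theorem for Serrin epigraphs]\label{thm:main}
Let $1\le n\le7$, and let $u$ be a bounded solution of \eqref{eq:serrin} such that
\begin{equation}\label{eq:fM}
 f\Bigl(\sup_\Omega u\Bigr)\le0.
\end{equation}
Then $\varphi$ is affine, and $u$ is an increasing function of the distance to $\partial\Omega$. In particular, this holds for every bounded solution when $f$ is of Allen--Cahn type.
\end{theorem}

Condition \eqref{eq:fM} is the one used in \cite{BCN93} for the Dirichlet problem in a halfspace. It allows $f$ to change sign and to have degenerate zeros. By \cite{DPW}, the bound $n\le7$ is optimal.

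We follow the compactness--rigidity scheme that Chen and Lan \cite{ChenLan} used for anisotropic minimal graphs. Limits of rescaled graphs bound directed Euclidean perimeter minimizers, and these are halfspaces for $n\le7$. An improvement of flatness then contradicts the nonflatness of the graph at a suitably chosen scale. In \cite{ChenLan}, minimality comes from a calibration. Here it comes from a volume inequality which uses the mean curvature of $\partial\Omega$ only at points touched by large balls. For exterior balls, a Modica-type estimate gives the required sign. For interior balls of radius $r$, we prove that the mean curvature at the contact point is $o(1/r)$. The main obstacle is that the complement of $\Omega$ might be a thin perforated wall near such a point. We exclude this with the stress tensor and a neck-shaped barrier.

Several ingredients are borrowed. The gradient bound goes back to Modica \cite{Modica}. For overdetermined problems, that bound and the resulting sign of the mean curvature are found in \cite{WW,RSW}. We reprove them for Lipschitz $f$ by a two-point argument, as in \cite{AX}. Measuring contact sets, and treating a level set as if it solved an equation of its own, are ideas of Savin \cite{Savin07,Savin09,Savin17}. The sharp Jacobian bound is the one in Cabr\'e's proof of the isoperimetric inequality \cite{Cabre}. The neck barrier is modeled on \cite{HM}, the blow-up at two-sided points on \cite{Weiss}, and the hodograph argument on \cite{KN}.

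The theorem does not cover the cases $f(\sup u)>0$ or $c=0$. Neither of them can occur under \eqref{eq:AC}.

Section~\ref{sec:barriers} contains the gradient bound, a sharp lower barrier, and a maximum principle for the linearized equation. Section~\ref{sec:rigidity} is purely geometric and classifies entire graphs that are asymptotically minimal at contact points. In Section~\ref{sec:flat}, we verify this property for $\partial\Omega$ with the help of De Silva's regularity theorem, and deduce Theorem~\ref{thm:main}.

\section{Gradient Bound and Sliding Barriers}\label{sec:barriers}

In this section we compare $u$ with the one-dimensional profile from both sides. We begin with some notation. Set
\[
 \Sigma:=\partial\Omega,\qquad \Omega^+:=\Omega,\qquad
 \Omega^-:=\{x_{n+1}<\varphi(x)\},\qquad K^\pm:=\overline{\Omega^\pm}.
\]
Let $H^\pm$ be the sum of the principal curvatures of $\Sigma$ with respect to the outer normal of $\Omega^\pm$. The sign is such that a ball of radius $r$ has mean curvature $n/r$. Thus $H^+=-H^-$. We extend $u$ by zero to $\Omega^-$ and write
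\[
 M:=\sup u,\qquad F(t):=\int_0^tf,\qquad \overline F:=\max_{[0,M]}F.
\]

\begin{lemma}[Gradient bound]\label{lem:modica}
We have $\frac12|Du|^2+F(u)\le\overline F$ in $\overline\Omega$.
\end{lemma}

\begin{proof}
We first show that $c^2/2\le\overline F$. Otherwise, choose $c'\in(0,c)$ with $(c')^2/2>\overline F$, and let
\[
 \gamma''+\eps\gamma'+f(\gamma)=0,\qquad\gamma(0)=0,\quad\gamma'(0)=c'.
\]
For $\eps=0$ the quantity $\frac12(\gamma')^2+F(\gamma)$ is constant. Hence there is $\ell>0$ such that $\gamma'>0$ on $[0,\ell]$ and $\gamma(\ell)>M$. We fix a small $\eps>0$ for which this remains true, and take $r>n/\eps$. On $\overline B_{r+\ell}(Y)$, the function $\Psi_Y(X):=\gamma((|X-Y|-r)^+)$ satisfies $\Delta\Psi_Y+f(\Psi_Y)<0$ wherever it is positive.

Move $Y$ upward along a vertical line, starting from a position where $\overline B_{r+\ell}(Y)\subset\Omega^-$. There is a first position at which $u(X_0)\ge\Psi_Y(X_0)$ for some $X_0\in\overline\Omega\cap\overline B_{r+\ell}(Y)$. At this position $u\le\Psi_Y$ in $B_{r+\ell}(Y)$, and $X_0$ lies in this open ball because $\gamma(\ell)>M$. If $X_0\in\Omega$, this contradicts the strict differential inequality. If $X_0\in\Sigma$, it gives $c\le c'$, again a contradiction.

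Now fix any $\Gamma>\overline F$, and let $\gamma$ instead solve
\[
 \gamma''(t)+\eps t\gamma'(t)+f(\gamma(t))=0,\qquad\gamma(0)=0,\quad\gamma'(0)=\sqrt{2\Gamma}>c.
\]
For a small fixed $\eps>0$, we again have $\gamma'>0$ on some $[0,\ell]$ with $\gamma(\ell)>M$. Moreover, $\frac12(\gamma')^2+F(\gamma)\le\Gamma$. The function $V:=\gamma^{-1}(u)$ is bounded and continuous on $\R^{n+1}$, and
\begin{equation}\label{eq:V}
 \Delta V=\eps V+\frac{\gamma''(V)}{\gamma'(V)}\bigl(1-|DV|^2\bigr)\quad\text{in }\Omega.
\end{equation}
Suppose that $V$ is not $1$-Lipschitz. Then there is $a>0$ such that, for all small $\eta>0$, the function
\[
 V(X)-V(Y)-|X-Y|-\eta\sqrt{1+|X|^2}
\]
attains a maximum larger than $a$ at some pair $(X,Y)$. In particular, $V(X)-V(Y)>a$, so $X\ne Y$ and $X\in\Omega$. From $Y$ toward $X$, the function $V$ grows at rate at least one. Since $|DV|<1$ on $\Sigma$ and $V=0$ in $\Omega^-$, this forces $Y\in\Omega$. The first order conditions give $|DV(Y)|=1$ and $\bigl||DV(X)|-1\bigr|\le\eta$. Translating both points simultaneously gives $\Delta V(X)-\Delta V(Y)\le(n+1)\eta$. By \eqref{eq:V}, $\eps a\le C\eta$, which is false for small $\eta$.

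Thus $|Du|\le\gamma'(V)$, and so $\frac12|Du|^2+F(u)\le\Gamma$. Let $\Gamma\downarrow\overline F$.
\end{proof}

Put $W:=\overline F-F$. Then $W\ge0$ on $[0,M]$, $W(0)\ge c^2/2>0$, and $|Du|^2\le2W(u)$. If $W(t_0)=W'(t_0)=0$, then $|Du|\le C|u-t_0|$, so the nonconstant function $u$ omits the value $t_0$ in the connected set $\Omega$. Since $u$ takes every value in $(0,M)$, we conclude that $W>0$ on $[0,M)$. Therefore $W(M)=0$ and $W'(M)\le0$. By \eqref{eq:fM}, $W'(M)=-f(M)\ge0$, and hence $W'(M)=0$.

It follows that $u<M$ and $W(t)\le C(M-t)^2$. The solution of
\[
 g'=\sqrt{2W(g)},\qquad g(0)=0,
\]
is therefore an increasing diffeomorphism from $[0,\infty)$ onto $[0,M)$, with $g''+f(g)=0$. Define
\[
 v:=g^{-1}(u),\qquad m:=(g')^2.
\]
The function $v$ is unbounded and $1$-Lipschitz on $\R^{n+1}$, vanishes exactly on $K^-$, and satisfies
\begin{equation}\label{eq:v}
 \Delta v=\frac{m'(v)}{2m(v)}\bigl(1-|Dv|^2\bigr)\quad\text{in }\Omega.
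\end{equation}
The weight $m$ is positive and bounded, and $\int_0^\infty m=\int_0^M\sqrt{2W}<\infty$. We may thus set
\[
 b(t):=\int_0^t\frac1{m(t')}\Bigl(\int_{t'}^\infty m\Bigr)dt'.
\]

The next lemma shows that, in a large interior ball, $v$ is almost as large as the distance to the boundary of the ball.

\begin{lemma}[Interior balls]\label{lem:barrier}
For large $r$ there are increasing $C^1$ functions $\sigma_r\colon[0,T_r)\to[0,r/2]$, with $\sigma_r(0)=0$ and $T_r\to\infty$, such that
\begin{equation}\label{eq:sigma}
 r\bigl(\sigma_r(t)-t\bigr)\longrightarrow2n\,b(t)\quad\text{in }C^1_{\rm loc}([0,\infty))\text{ as }r\to\infty,
\end{equation}
and such that, whenever $B_r(Y)\subset\Omega$ and $0\le t<T_r$,
\begin{equation}\label{eq:barrier}
 v\ge t\quad\text{on }\overline B_{r-\sigma_r(t)}(Y).
\end{equation}
\end{lemma}

\begin{proof}
For $\lambda\in(r^{-3/2},2r^{-3/2})$, let
\[
 W_r(\tau):=W(\tau)-\frac{2n}r\int_\tau^M\sqrt{2W}-\lambda .
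\]
For large $r$ we have $W_r(0)>0>W_r(M)$. Let $\tau_r$ be the first zero of $W_r$. Then $\tau_r\to M$ as $r\to\infty$. Set $\ell:=\int_0^{\tau_r}(2W_r)^{-1/2}$. For each $\tau$, the mean value in $\lambda$ of $(2W_r(\tau))^{-1/2}\chi_{\{W_r(\tau)>0\}}$ is at most $\sqrt2\,r^{3/4}$. By Fubini's theorem, we can fix $\lambda$ so that $\ell\le\sqrt2Mr^{3/4}\le r/2$.

Let $\Psi'=\sqrt{2W_r(\Psi)}$ on $[0,\ell]$ with $\Psi(0)=0$, and let $\Psi=\tau_r$ on $[\ell,\infty)$. Then $\Psi\in C^{1,1}$, and on $[0,\ell)$
\[
 \Psi''+f(\Psi)=\frac{2n}r\sqrt{2W(\Psi)}\ge\frac{2n}r\Psi'.
\]
Also $f(\tau_r)\ge0$, because $W_r'(\tau_r)\le0$. Since $\ell\le r/2$, the function $\Psi_Y(X):=\Psi(r-|X-Y|)$ satisfies $\Delta\Psi_Y+f(\Psi_Y)\ge0$ almost everywhere in $B_r(Y)$. It vanishes on $\partial B_r(Y)$.

The set $\{Y:\overline B_r(Y)\subset\Omega\}$ is an open epigraph, so it is connected. Consider its subset on which $u>\Psi_Y$ throughout $\overline B_r(Y)$. This subset is open, and it is relatively closed by the strong maximum principle. It is nonempty because $v$ is unbounded and $1$-Lipschitz. Hence it is the whole set. By approximation with upward translates, $u\ge\Psi_Y$ whenever $B_r(Y)\subset\Omega$.

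This gives \eqref{eq:barrier} with $T_r:=g^{-1}(\tau_r)$ and $\sigma_r:=\Psi^{-1}\circ g$. Finally,
\[
 \sigma_r'(t)=\Bigl(\frac{W(g(t))}{W_r(g(t))}\Bigr)^{1/2}
 =\Bigl(1-\frac{4n}r\,b'(t)-\frac{2\lambda}{m(t)}\Bigr)^{-1/2},
\]
and \eqref{eq:sigma} follows since $\lambda=o(1/r)$.
\end{proof}

The two estimates together determine the Neumann constant and the sign of the mean curvature.

\begin{lemma}\label{lem:meanconvex}
On $\Sigma$ we have $|Dv|=1$ and $H^-\ge0$.
\end{lemma}

\begin{proof}
Lower a ball of radius $r$ inside $\Omega$ until it touches $\Sigma$. At the contact point, \eqref{eq:barrier} gives $|Dv|\ge1/\sigma_r'(0)$. Since $|Dv|$ is constant on $\Sigma$ and at most one, letting $r\to\infty$ yields $|Dv|=1$ there.

Thus $\nu=Dv$ is the outer unit normal of $\Omega^-$, and $\Delta v=0$ on $\Sigma$ by \eqref{eq:v}. As $|Dv|\le1$ in $\Omega$, we obtain
\[
 H^-=\Delta v-D^2v[\nu,\nu]=-\tfrac12\partial_\nu|Dv|^2\ge0.\qedhere
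\]
\end{proof}

The linearization of \eqref{eq:v} at a planar solution is the operator
\[
 \Lop w:=\frac1{m(t)}\diver\bigl(m(t)Dw\bigr),\qquad (y,t)\in\R^n\times(0,\infty).
\]
Note that $\Lop b=-1$. The integrability of $m$ yields the following maximum principle.

\begin{lemma}\label{lem:mp}
Suppose that $\Lop w=0$ and $w\le C(1+|y|^2+b(t))$ in $\{t>0\}$, and that $\limsup w\le0$ at every point of $\{t=0\}$. Then $w\le0$.
\end{lemma}

\begin{proof}
Let $S(t):=\int_0^tm^{-1}$, which tends to infinity with $t$. For $T>0$, set
\[
 Z_T(y,t):=\frac{S(t)}{S(T)}\bigl(1+|y|^2+b(T)\bigr)
 +\frac{2n}{S(T)}\int_0^t\frac1{m(t')}\Bigl(\int_{t'}^TmS\Bigr)dt'.
\]
In the strip $\{0\le t\le T\}$ we have $Z_T\ge0$ and $\Lop Z_T=0$, and $w\le CZ_T$ on $\{t=T\}$. If $k>0$ and $k^2(1+b(T))\le1$, the function $(1+b(t))\sum_i\cosh(ky_i)$ is a positive supersolution in the strip, growing exponentially in $|y|$. Subtracting a small multiple of it and applying the maximum principle, we get $w\le CZ_T$ in the strip.

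As $T\to\infty$, we have $b(T)/S(T)\to0$ because $\int_t^\infty m\to0$. Also $S(T)^{-1}\int_0^TmS\to0$ by dominated convergence. Hence $Z_T\to0$ pointwise.
\end{proof}

\section{Classification of Asymptotically Minimal Graphs}\label{sec:rigidity}

In this section $\varphi\in C^2(\R^n)$ is arbitrary, and the equation plays no role. For $r>0$, let $\delta^\pm(r)$ be the least $\delta\in[0,\infty]$ such that
\[
 H^\pm\ge-\delta/r\quad\text{on }\Sigma\cap\partial B
 \quad\text{for every open ball }B\subset\Omega^\pm\text{ of radius }r.
\]
These numbers are invariant under rigid motions. If $\Sigma$ is replaced by $\Sigma/L$, they become $\delta^\pm(Lr)$.

\begin{proposition}\label{prop:bernstein}
Let $1\le n\le7$. If $\delta^+(r)\to0$ and $\delta^-(r)\to0$ as $r\to\infty$, then $\varphi$ is affine.
\end{proposition}

The following inequality takes the place of a calibration.

\begin{lemma}[Volume inequality]\label{lem:volume}
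Fix a sign and $r>0$ with $\delta^\mp(r)<\infty$. Let $\psi,\eta\ge0$ be Borel functions on $\R^{n+1}$. Assume that, whenever $\psi(Y)>0$, the set $K^\pm\cap\overline B_r(Y)$ is nonempty and $\eta\ge\psi(Y)$ on it. Then
\begin{equation}\label{eq:volume}
 \int_{\R^{n+1}}\psi\le e^{\delta^\mp(r)}\int_{K^\pm}\eta .
\end{equation}
In particular,
\begin{equation}\label{eq:density}
 |K^\pm\cap B_{2r}(X)|\ge e^{-\delta^\mp(r)}|B_r|\qquad\text{for every }X\in K^\pm.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, we treat $K^+$ and write $\delta=\delta^-(r)$. Set
\[
 V:=x_{n+1}-\varphi(x),\qquad\nu:=DV/|DV|,\qquad\Pi(X):=X-r\nu(X).
\]
Let $\mathcal C$ be the closed set of points $X$ such that $V\le V(X)$ on $\overline B_r(\Pi(X))$.

Suppose that $\psi(Y)>0$, and let $X$ maximize $V$ on $\overline B_r(Y)$. This ball meets $K^+=\{V\ge0\}$, so $X\in K^+$ and $\eta(X)\ge\psi(Y)$. Since $DV\ne0$, the point $X$ lies on the sphere and $Y=\Pi(X)$. Thus $X\in\mathcal C$, and the area formula for the $C^1$ map $\Pi$ gives
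\[
 \int\psi\le\int_{\mathcal C\cap K^+}\eta\,|\det D\Pi| .
\]

The level sets of $V$ are vertical translates of $\Sigma$. At $X\in\mathcal C$, the level set through $X$ is touched from below by a ball of radius $r$. Its principal curvatures therefore satisfy $\kappa_i\le1/r$ and $\sum\kappa_i\ge-\delta/r$. The matrix $D\nu$ takes values in $\nu^\perp$, and its restriction to $\nu^\perp$ is the shape operator. By the arithmetic--geometric mean inequality,
\[
 0\le\det D\Pi=\prod_{i=1}^n(1-r\kappa_i)\le\Bigl(1+\frac\delta n\Bigr)^n\le e^\delta .
\]
This proves \eqref{eq:volume}. For \eqref{eq:density}, take $\psi=\chi_{B_r(X)}$ and $\eta=\chi_{B_{2r}(X)}$.
\end{proof}

We say that closed sets converge if their distance functions converge locally uniformly. We shall use the classification of directed minimizers in the form of \cite[Proposition~3.1]{ChenLan}, which rests on the work of De Giorgi and Simons (see \cite[Chapter~17]{Giusti}):

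\smallskip
\noindent\emph{Let $n\le7$, and let $E\subset\R^{n+1}$ be a global perimeter minimizer such that neither $E$ nor its complement is null. If $E+ta\subset E$ for a unit vector $a$ and all $t>0$, then $E$ is a halfspace up to a null set.}

\begin{lemma}[Compactness]\label{lem:blowdown}
Assume the hypotheses of Proposition~\ref{prop:bernstein} and $0\in\Sigma$. If $L_j\to\infty$, then along a subsequence the sets $K^\pm/L_j$ converge to the two closed halfspaces bounded by a hyperplane through the origin.
\end{lemma}

\begin{proof}
Pass to a subsequence so that $K_j^\pm:=K^\pm/L_j\to K_\infty^\pm$. Then $K_\infty^+\cup K_\infty^-=\R^{n+1}$. For each fixed $r>0$, \eqref{eq:volume} holds for $K_j^\pm$ with a constant tending to one.

We first show that the two limits do not overlap. Let $A\subset K_\infty^+\cap K_\infty^-$ be compact, and put $A_r:=A+\overline B_r$. For large $j$, we may apply \eqref{eq:volume} to both $K_j^+$ and $K_j^-$, with $\psi=\chi_A$ and $\eta=\chi_{A_r}$. Adding the two inequalities and letting $j\to\infty$ gives $2|A|\le|A_r|$. Letting $r\to0$, we find $|A|=0$. Hence $K_\infty^+\cap K_\infty^-$ is null, and $\chi_{K_j^\pm}\to\chi_{K_\infty^\pm}$ almost everywhere.

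Let $K$ be either limit set, and write $d:=\dist(\cdot,K)$. For $0\le\eta\in C_c^1(\R^{n+1})$, put $\eta_r(Y):=\min_{\overline B_r(Y)}\eta$. Apply \eqref{eq:volume} with $\psi=\eta_r\chi_{\{\dist(\cdot,K_j^\pm)<r\}}$. Fatou's lemma yields $\int_{\{d<r\}}\eta_r\le\int_K\eta$. In terms of $h_r:=(1-d/r)^+$, this reads
\[
 \int\eta_r|Dh_r|\le\int_K\frac{\eta-\eta_r}r .
\]
As $r\to0$, we have $h_r\to\chi_K$ in $L^1_{\rm loc}$, while $\eta_r\to\eta$ and $(\eta-\eta_r)/r\to|D\eta|$ uniformly. By lower semicontinuity, $K$ has locally finite perimeter and
\begin{equation}\label{eq:calib}
 \int\eta\,d|D\chi_K|\le\int_K|D\eta| .
\end{equation}

Now let $G$ have locally finite perimeter, with $G\triangle K_\infty^+$ bounded. Let $w_k$ be mollifications of $\chi_G$, and let $0\le\zeta\in C_c^1$ equal one on a ball compactly containing $G\triangle K_\infty^+$. Use \eqref{eq:calib} with $\eta=\zeta(1-w_k)$ for $K_\infty^+$ and with $\eta=\zeta w_k$ for $K_\infty^-$. The two sets have the same perimeter measure, so the sum of these inequalities gives
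\[
 \int\zeta\,d|D\chi_{K_\infty^+}|
 \le\int\zeta|Dw_k|+\int|D\zeta|\,|w_k-\chi_{K_\infty^+}|
 \longrightarrow\int\zeta\,d|D\chi_G| .
\]
Thus $K_\infty^+$ is a global perimeter minimizer. Clearly $K_\infty^++te_{n+1}\subset K_\infty^+$ for $t>0$.

By \eqref{eq:density}, each of the closed sets $K_\infty^\pm$ has positive measure in every ball centered at one of its points. Both contain the origin. The classification above therefore applies, and the two sets are exactly closed halfspaces.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bernstein}]
Assume that $0\in\Sigma$ and that $\Sigma$ is not a hyperplane. Let $\beta(L)$ be the least $\eps\ge0$ for which there is a unit vector $e(L)$ with
\[
 K^\pm\cap B_L\subset\{\pm X\cdot e(L)\ge-\eps L\}\qquad\text{for both signs}.
\]
Then $\beta(L)>0$ for large $L$, and $\beta(L)\to0$ by Lemma~\ref{lem:blowdown}. Choose $L_j\ge j$ with
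\[
 \eps_j:=\beta(L_j)\ge\tfrac12\sup_{L\ge j}\beta(L).
\]
Let $K_j^\pm$ be the sets $K^\pm/L_j$, rotated so that $e(L_j)$ is the positive $s$-direction in coordinates $X=(y,s)\in\R^n\times\R$.

For $L\ge L_j$ we have $\beta(L)\le2\eps_j$. This implies $|e(2L)-e(L)|\le16\eps_j$. Indeed, otherwise the point at distance $L/2$ from the origin in the direction $e(2L)-e(L)$ would belong to neither $K^+$ nor $K^-$. Summing over dyadic scales, we obtain
\begin{equation}\label{eq:growth}
 \pm s\ge-C_0\eps_j(1+|X|)^{3/2}\qquad\text{on }K_j^\pm,
\end{equation}
with $C_0$ independent of $j$. Along a subsequence, the stretched sets $\{(y,\tau):(y,\eps_j\tau)\in K_j^\pm\}$ converge to closed sets $\widehat K^\pm$ covering $\R^{n+1}$. Define
\[
 \underline w(y):=\min\{\tau:(y,\tau)\in\widehat K^+\},\qquad
 \overline w(y):=\max\{\tau:(y,\tau)\in\widehat K^-\}.
\]
These functions are lower and upper semicontinuous, respectively. They satisfy $\underline w(0)\le0\le\overline w(0)$ and
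\[
 -C_0(1+|y|)^{3/2}\le\underline w\le\overline w\le C_0(1+|y|)^{3/2}.
\]

We claim that $\underline w$ is superharmonic. Let a quadratic polynomial $P$ touch $\underline w$ strictly from below at $y_0$ on $\{|y-y_0|\le\rho\}$, where $\rho\le1$. Let $X_j=(y_j,s_j)$ minimize $s/\eps_j-P(y)$ on $K_j^+\cap\{|y-y_0|\le\rho,\ |s|\le1\}$. Then $y_j\to y_0$ and $s_j=O(\eps_j)$. The graph of $\eps_jP$ plus a constant touches $K_j^+$ from below at $X_j$. Hence the mean curvature of $K_j^-$ satisfies
\[
 H_j^-(X_j)\le-\eps_j\bigl(\Delta P+o(1)\bigr).
\]
Moreover, there is $\Lambda>0$ independent of $j$ such that
\[
 s-s_j-\eps_jDP(y_j)\cdot(y-y_j)\ge-\tfrac12\Lambda\eps_j|X-X_j|^2\qquad\text{on }K_j^+.
\]
This follows from the choice of $X_j$ when $|X-X_j|\le\rho/2$, and from \eqref{eq:growth} otherwise. It shows that the open ball of radius $1/(\Lambda\eps_j)$ tangent from below at $X_j$ is disjoint from $K_j^+$. The hypothesis on $\delta^-$ now gives $H_j^-(X_j)\ge-o(\eps_j)$, and so $\Delta P\le0$. Thus $\underline w$ is superharmonic in the viscosity sense, and hence in the mean value sense. In the same way, $\overline w$ is subharmonic.

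Next we show that $\underline w=\overline w$. Fix $\rho>0$ and $\sigma\in(0,1)$, and set $T:=C_0(\rho+3)^{3/2}$. For $|y'|<\rho$ and $|\tau|<T$, consider the closed ball of radius $1/(\Lambda\eps_j)$ with highest point $Q=(y',\eps_j\tau)$, namely
\[
 \bigl\{X:s\le\eps_j\tau-\tfrac12\Lambda\eps_j|X-Q|^2\bigr\}.
\]
By \eqref{eq:growth}, a point $X\in K_j^+$ in this ball satisfies $\frac12\Lambda|X-Q|^2\le T+C_0(1+|X|)^{3/2}$. We fix $\Lambda$, independently of $j$, so large that this forces $|X-Q|\le\sigma$. Then $X$ lies in the cylinder
\[
 Z_j:=\{|y|\le\rho+\sigma,\ |s|\le\eps_jT\}.
\]
If $\tau>\underline w(y')$, the ball does meet $K_j^+$ for all large $j$. Apply \eqref{eq:volume} with $\eta=\chi_{Z_j}$, taking for $\psi$ the indicator of the centers of those balls which meet $K_j^+$. By Fatou's lemma,
\[
 \int_{\{|y|<\rho\}}(T-\underline w)\le\liminf_j\frac{|K_j^+\cap Z_j|}{\eps_j}.
\]
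The same estimate holds for $T+\overline w$ and $K_j^-$. Adding the two, we find
\[
 \int_{\{|y|<\rho\}}(2T+\overline w-\underline w)\le2T\,\bigl|\{|y|<\rho+\sigma\}\bigr|.
\]
Letting $\sigma\to0$ shows that $\overline w=\underline w$ almost everywhere. The mean value inequalities then give $\overline w\le\underline w$ everywhere.

The common function is harmonic, vanishes at the origin, and has subquadratic growth. It is therefore of the form $p\cdot y$. Together with \eqref{eq:growth}, this gives
\[
 K_j^\pm\cap B_1\subset\{\pm(s-\eps_j\,p\cdot y)\ge-o(\eps_j)\}.
\]
Hence $\beta(L_j)=o(\eps_j)$, contrary to the definition of $\eps_j$.
\end{proof}

\section{Flat Compactness and Proof of Theorem \ref{thm:main}}\label{sec:flat}

We return to the solution $u$. Lemma~\ref{lem:meanconvex} gives $\delta^-\equiv0$, and it remains to prove that $\delta^+(r)\to0$. We keep the coordinates $X=(y,s)$ and denote by $e_s$ the unit vector in the $s$-direction. We first recall De Silva's regularity theorem, with the uniform estimate provided by its proof.

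\begin{lemma}[{\cite[Theorem~1.1]{DeSilva}}]\label{lem:desilva}
There are dimensional constants $\bar\eps,\alpha,C>0$ with the following property. Let $w\ge0$ be a viscosity solution in $B_1$ of
\[
 \Delta w=h\ \text{ in }\{w>0\},\qquad|Dw|=1\ \text{ on }\partial\{w>0\},
\]
where $h$ is continuous and $|h|\le\bar\eps$. If $0\in\partial\{w>0\}$ and $(s-\bar\eps)^+\le w\le(s+\bar\eps)^+$ in $B_1$, then $\partial\{w>0\}\cap B_{1/2}$ is a graph in the $s$-direction with $C^{1,\alpha}$ norm at most $C$.
\end{lemma}

A \emph{contact sequence} consists of radii $r_j\to\infty$ and images $(\Omega_j,v_j)$ of $(\Omega,v)$ under rigid motions, such that
\[
 0\in\partial\Omega_j,\qquad B_{r_j}(r_je_s)\subset\Omega_j .
\]
We pass to subsequences without further mention. Since $v_j$ is $1$-Lipschitz and $v_j(0)=0$, we may assume that $v_j\to v_\infty$ locally uniformly. In $\{v_\infty>0\}$ the convergence holds in $C^2_{\rm loc}$, and $v_\infty$ solves \eqref{eq:v} there.

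Lemma~\ref{lem:barrier} gives $v_\infty\ge s$, while the Lipschitz bound gives $v_\infty(0,s)\le s$ for $s>0$. The strong maximum principle, applied to $g(v_\infty)-g(s)$, yields
\begin{equation}\label{eq:upperhalf}
 v_\infty=s\quad\text{in }\{s\ge0\}.
\end{equation}
Thus, on any compact subset of $\{(y,t):t>0\}$ and for large $j$, the relation
\[
 v_j\bigl(y,\,t+z_j(y,t)\bigr)=t
\]
defines a function $z_j$ with $z_j\to0$ in $C^2$. For $(p,q)\in\R^n\times(-1,\infty)$, set
\[
 \mathcal A(p,q):=\Bigl(\frac p{1+q},\ \frac12-\frac{1+|p|^2}{2(1+q)^2}\Bigr),
 \qquad\text{so that}\quad\mathcal A(0)=0,\quad D\mathcal A(0)=I.
\]
At corresponding points, $\mathcal A(Dz_j)=\bigl(-D_yv_j,\frac12(1-|Dv_j|^2)\bigr)$. The chain rule and \eqref{eq:v} give
\begin{equation}\label{eq:hodograph}
 \diver_{(y,t)}\bigl(m(t)\mathcal A(Dz_j)\bigr)=-m\Delta v_j+\tfrac12m'\bigl(1-|Dv_j|^2\bigr)=0 .
\end{equation}

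\begin{lemma}[Linearization]\label{lem:linear}
Along a contact sequence, $r_jz_j$ converges locally uniformly in $\{t>0\}$ to a function $z$ such that
\begin{equation}\label{eq:z}
 \Lop z=0,\qquad z(0,t)\ge0,\qquad z(y,t)\le\tfrac12|y|^2+2n\,b(t).
\end{equation}
\end{lemma}

\begin{proof}
The Lipschitz bound and $v_j(0)=0$ give $z_j(0,t)\ge0$. By \eqref{eq:barrier}, $v_j(y,s)\ge t$ when
\[
 s=r_j-\sqrt{(r_j-\sigma_{r_j}(t))^2-|y|^2}.
\]
Since $v_j$ increases with $s$ in the region considered, \eqref{eq:sigma} yields
\begin{equation}\label{eq:zj}
 r_jz_j\le\tfrac12|y|^2+2n\,b(t)+o(1)
\end{equation}
locally uniformly. By \eqref{eq:hodograph}, $z_j$ solves the linear equation
\begin{equation}\label{eq:linearj}
 \diver(m\,\mathcal B_jDz_j)=0,\qquad\mathcal B_j:=\int_0^1D\mathcal A(\tau Dz_j)\,d\tau\longrightarrow I.
\end{equation}
Harnack's inequality, applied to $C-r_jz_j\ge0$ on compact sets, shows that $r_jz_j$ is locally bounded. Interior estimates allow us to pass to the limit.
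\end{proof}

We now examine the other side of the plane $\{s=0\}$. The graph property rules out a thin wall of large extent.

\begin{lemma}\label{lem:neck}
There is no contact sequence with $v_\infty=|s|$.
\end{lemma}

\begin{proof}
Suppose there is one, and write $E_j:=\R^{n+1}\setminus\Omega_j=\{v_j=0\}$. We can choose $\lambda_j\to\infty$ so slowly that
\begin{equation}\label{eq:wall}
 E_j\cap B_{4\lambda_j}\subset\{|s|\le1\}.
\end{equation}
Consider the solid hyperboloid $G:=\{|y|^2-ns^2<1\}$, and put $G_j:=\lambda_j(G\cap B_3)$. Along the waist $\{|y|=1,\ s=0\}$, the principal curvatures of $\partial G$ are $1,\dots,1,-n$, and their sum is $-1$. Fix $\rho_0>0$ so small that the interior tangent balls of radius $\rho_0$, at all points of $\partial G$ near the waist, lie in $G\cap B_3$.

Let $a_j$ be the image of the direction $e_{n+1}$ under the $j$th rigid motion. For $h\ge0$ we have $E_j-ha_j\subset E_j$. This set contains the origin when $h=0$, and it misses $\overline{G_j}$ when $h$ is large. Let $h_j$ be the largest $h$ for which it meets $\overline{G_j}$, and let $X_j$ be a common point. Then
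\[
 G_j\subset\Omega_j-h_ja_j,\qquad X_j\in\partial G_j\cap\partial(\Omega_j-h_ja_j).
\]
By \eqref{eq:wall}, the points $X_j/\lambda_j$ lie on $\partial G$ and approach the waist.

Apply to $\Omega_j-h_ja_j$ a rigid motion taking $X_j$ to the origin and the inner normal of $G_j$ at $X_j$ to $e_s$. We obtain a new contact sequence, with radii $r_j':=\rho_0\lambda_j$. In the new coordinates, $\partial G_j$ is given near the origin by
\[
 s=\bigl(P(y)+o(1)\bigr)/r_j',
\]
where $P$ is a quadratic form with $\Delta P=-\rho_0$ and the error tends to zero in $C^1_{\rm loc}$. Let $z$ be the limit given by Lemma~\ref{lem:linear} for the new sequence. For each $y$, we repeat the derivation of \eqref{eq:zj} with the ball of radius $r_j'$ tangent to $\partial G_j$ at the point over $y$. This gives
\[
 z(y,t)\le P(y)+2n\,b(t).
\]
The function $w:=z-P+\rho_0b$ satisfies $\Lop w=0$ and $w\le(2n+\rho_0)b$. By Lemma~\ref{lem:mp}, $w\le0$. Hence $z(0,t)\le-\rho_0b(t)<0$, which contradicts \eqref{eq:z}.
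\end{proof}

In fact, the wall cannot become thin at even one point.

\begin{lemma}[Flatness]\label{lem:flat}
For a contact sequence and any $R>0$, there are $\tau>0$ and $\eps_j\to0$ such that
\[
 (s-\eps_j)^+\le v_j\le(s+\eps_j)^+\quad\text{in }\{|y|\le R,\ |s|\le\tau\}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of all subsequential limits of points $X_j\in\overline{\Omega_j}$. It suffices to show that $\mathcal D\cap\{s<0\}$ has no accumulation point on $\{s=0\}$. Indeed, $v_j$ then vanishes on $\{|y|\le R,\ -\tau\le s\le-\eps_j\}$ for suitable $\tau$ and $\eps_j\to0$, and the lemma follows from \eqref{eq:upperhalf} and the Lipschitz bound.

Suppose that $X_0\in\{s=0\}$ is such an accumulation point, and set
\[
 \theta:=\limsup_{X\to X_0,\ s<0}\frac{v_\infty(X)}{|s|}.
\]
We first check that $\theta<1$. In $\{s<0\}$, the function $h:=|s|-v_\infty$ is nonnegative. Where $v_\infty>0$, we have $0\le1-|Dv_\infty|^2\le2|Dh|$, so \eqref{eq:v} gives $\Delta h\le C|Dh|$ on bounded sets. Where $v_\infty=0$, the linear function $-s$ touches $h$ from above. The inequality therefore holds throughout $\{s<0\}$ in the viscosity sense. By Lemma~\ref{lem:neck}, $h\not\equiv0$, and so $h>0$ by the strong maximum principle. Hopf's barrier, used in the unit balls tangent to $\{s=0\}$ near $X_0$, gives $h\ge\theta_0|s|$ near $X_0$ for some $\theta_0>0$. Thus $\theta<1$.

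Choose $X_k=(y_k,-\tau_k)\in\mathcal D$ with $\tau_k>0$, $X_k\to X_0$ and $v_\infty(X_k)/\tau_k\to\theta$. If $\theta>0$, this is possible because $\{v_\infty>0\}\subset\mathcal D$. If $\theta=0$, it is possible by the choice of $X_0$. Take $j_k$ so large that
\[
 |v_{j_k}-v_\infty|\le\tau_k^2\ \text{ in }B_1(X_0),\qquad
 \dist\bigl(X_k,\overline{\Omega_{j_k}}\bigr)\le\tau_k^2,
\]
and define
\[
 w_k(X):=\tau_k^{-1}v_{j_k}\bigl((y_k,0)+\tau_kX\bigr),\qquad\chi_k:=\chi_{\{w_k>0\}}.
\]
We may assume that $w_k\to w$ locally uniformly and $\chi_k\to\chi$ weakly-$*$ in $L^\infty$.

By \eqref{eq:v}, $\Delta w_k\ge-C\tau_k$ on compact sets in the sense of distributions, since the free boundary contributes a positive measure. Hence $w$ is subharmonic and the measures $\Delta w_k$ are locally uniformly bounded. Integration by parts and uniform convergence then give $Dw_k\to Dw$ in $L^2_{\rm loc}$. We have $w=s$ in $\{s\ge0\}$. In $\{s<0\}$ we have $w\le\theta|s|$, with equality at $-e_s$. By the strong maximum principle, $w=\theta|s|$ there.

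Now consider the stress tensor
\[
 \mathcal T:=m(v)\chi_\Omega\bigl[(1+|Dv|^2)I-2Dv\otimes Dv\bigr].
\]
It is divergence free in $\Omega$ by \eqref{eq:v}, and it annihilates the normal along $\Sigma$ by Lemma~\ref{lem:meanconvex}. Thus $\diver\mathcal T=0$ in the sense of distributions in all of $\R^{n+1}$. After the rigid motions and rescalings above, we may pass to the limit and obtain
\[
 \diver\bigl[(\chi+|Dw|^2)I-2Dw\otimes Dw\bigr]=0 .
\]
The $s$-component of this identity reads $\partial_s\bigl(\chi-(\partial_sw)^2\bigr)=0$. Since $\chi=\partial_sw=1$ in $\{s>0\}$, we get
\[
 \chi=\theta^2\quad\text{almost everywhere in }\{s<0\}.
\]
If $\theta>0$, then $w>0$ and hence $\chi=1$ in $\{s<0\}$, contradicting $\theta<1$. If $\theta=0$, then $|\{w_k>0\}\cap B_1(-e_s)|\to0$. But the closure of $\{w_k>0\}$ contains points tending to $-e_s$. This contradicts \eqref{eq:density}, which holds for $K^+$ at all scales because $\delta^-\equiv0$.
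\end{proof}

We can now linearize up to the boundary.

\begin{lemma}\label{lem:curvature}
Along a contact sequence, $r_jH_j^-(0)\to0$, where $H_j^-$ is the mean curvature of $\R^{n+1}\setminus\Omega_j$.
\end{lemma}

\begin{proof}
Fix $R>0$. The right-hand side of \eqref{eq:v} is bounded where $v$ is bounded. It vanishes on $\Sigma$, so it extends continuously by zero. By Lemma~\ref{lem:flat}, we may therefore apply Lemma~\ref{lem:desilva} to $v_j$, after rescaling, in balls of a small fixed radius centered on $\partial\Omega_j$. Near $\{|y|\le R,\ s=0\}$, the boundaries $\partial\Omega_j$ are thus graphs with uniform $C^{1,\alpha}$ bounds. By \cite[Section~8.11]{GT}, the functions $v_j$ are uniformly $C^{1,\alpha}$ up to these graphs.

Consequently, on every compact subset of $\{t\ge0\}$ and for large $j$, the function $z_j$ is defined and of class $C^2$, and $z_j\to0$ in $C^{1,\alpha/2}$. The boundary is the graph $s=z_j(y,0)$, and $z_j(0,0)=0$. Estimate \eqref{eq:zj} now holds up to $t=0$.

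The condition $|Dv_j|=1$ says that the last component of $\mathcal A(Dz_j)$ vanishes on $\{t=0\}$. Hence $z_j$ solves \eqref{eq:linearj} with homogeneous conormal boundary condition. Harnack's inequality, after even reflection, shows that $r_jz_j$ is bounded on compact subsets of $\{t\ge0\}$. Differentiating the weak form of \eqref{eq:hodograph}, we see that $\partial_{y_i}z_j$ also solves a homogeneous conormal problem, with coefficient matrix $m\,D\mathcal A(Dz_j)$. Both coefficient matrices are uniformly elliptic and uniformly H\"older continuous on compact sets. We apply the conormal Schauder estimates \cite{Lieberman} first to $r_jz_j$ and then to $r_j\partial_{y_i}z_j$. It follows that the limit $z$ is continuous up to $t=0$, and that
\[
 r_jz_j(\cdot,0)\longrightarrow z_0:=z(\cdot,0)\quad\text{in }C^2_{\rm loc}(\R^n).
\]
In particular, $r_jH_j^-\to-\Delta z_0$ locally uniformly.

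By Lemma~\ref{lem:meanconvex}, $z_0$ is superharmonic, and $z_0(0)=0$. Let $z^\sharp$ be the average of $z$ over the action of $O(n)$ on $y$. Then $\Lop z^\sharp=0$, and $z^\sharp\le0$ on $\{t=0\}$ by the mean value inequality. The upper bound in \eqref{eq:z} also holds for $z^\sharp$, so Lemma~\ref{lem:mp} gives $z^\sharp\le0$. On the other hand, $z^\sharp(0,t)=z(0,t)\ge0$. By the strong maximum principle, $z^\sharp\equiv0$. Thus all spherical means of $z_0$ about the origin vanish, and $\Delta z_0(0)=0$.
\end{proof}

It remains to assemble these results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\delta^-\equiv0$ by Lemma~\ref{lem:meanconvex}. If $\delta^+(r)$ did not tend to zero, there would be $\delta>0$ and a contact sequence with $r_jH_j^-(0)\ge\delta$ for all $j$. This is excluded by Lemma~\ref{lem:curvature}. Proposition~\ref{prop:bernstein} therefore shows that $\varphi$ is affine.

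Let $d:=\dist(\cdot,\Sigma)$ in the halfspace $\Omega$. The Lipschitz bound gives $v\le d$. Applying Lemma~\ref{lem:barrier} to tangent balls and letting $r\to\infty$ gives $v\ge d$. Hence $u=g(d)$.

Finally, suppose that $f$ satisfies \eqref{eq:AC}. If $M<\mu$, then $f(t)\ge\delta t$ on $[0,M]$ for some $\delta>0$, so $u$ is a positive supersolution of $\Delta+\delta$ in $\Omega$. This is impossible, since $\Omega$ contains balls whose first Dirichlet eigenvalue is smaller than $\delta$. Thus $M\ge\mu$, and \eqref{eq:fM} holds.
\end{proof}

\end{document}
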